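\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\val}{val}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\oM}{\overline{\mathbf{M}}}
\newcommand{\oO}{\overline{\mathbf{\Omega}}}
\newcommand{\LM}{\mathrm{LM}}

\title[Connectedness of moduli of stable arrangements]{Connectedness of compactified moduli\\ of line and hyperplane arrangements}
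\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The moduli space of $n$ general hyperplanes in $\bP^{r-1}$ is an open subset of two projective moduli spaces: Lafforgue's space $\oO(r,n)$ and the Hacking--Keel--Tevelev space $\oM(r,n)$ of stable hyperplane arrangements. Both can have extra irreducible components, which parametrize non-smoothable objects. We prove that $\oM(3,n)$ and all the spaces $\oO(r,n)$ are nevertheless connected. In fact, they are rationally chain connected and simply connected, and their cohomology in positive degrees lies in the first step of the Hodge filtration.
\end{abstract}

\maketitle

\section{Introduction}

Every stable rational curve with $n$ marked points is a limit of smooth ones. The corresponding statement for $n$ lines in $\bP^2$ is false, which raises a basic question: can a stable arrangement at least be brought to a general one by a sequence of deformations and degenerations? To make this precise, let $\mathbf{X}(r,n)$ be the moduli space of $n$ hyperplanes in general position in $\bP^{r-1}$. We work over $\bC$ and assume $2\le r\le n-2$. Kapranov \cite{Kap93} compactified $\mathbf{X}(r,n)$ by the Chow quotient of the Grassmannian $G(r,n)$. This quotient is defined as a closure, and the associated moduli problems lead to larger schemes. One is the space $\oM(r,n)$ of \emph{stable hyperplane arrangements} of Hacking, Keel, and Tevelev \cite{HKT06}, a basic example of a moduli space of stable pairs (see also \cite{Ale15}). The other is \emph{Lafforgue's space} $\oO(r,n)$ \cite{Laf03}, which comes with a finite morphism
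$$\oO(r,n)\to\oM(r,n).$$

What is known about these spaces for large $n$ shows how complicated they are. Keel and Tevelev \cite{KT06} used Mn\"ev's universality theorem to find arbitrary singularities in the boundary strata, and proved that $\oO(r,n)$ is reducible in general. The space $\oM(r,n)$ has further components, which do not come from $\oO(r,n)$ \cite[\S3.4 and \S7]{HKT06}. To our knowledge, it has remained open whether all these components are connected to the main one. We begin with the case of lines in the plane.

\begin{theorem}\label{thm:lines}
Let $X=\oM(3,n)$.
\begin{enumerate}
\item Any two points of $X$ are joined by a chain of rational curves. In particular, $X$ is connected.
\item $X$ is simply connected in the classical topology.
\item $H^i(X,\bC)=F^1H^i(X,\bC)$ for all $i>0$, where $F^\bullet$ is the Hodge filtration.
\end{enumerate}
\end{theorem}

By (3), the weight zero part of $H^i(X,\mathbb{Q})$ vanishes for $i>0$, and $H^2(X,\bC)$ is of type $(1,1)$. We also show that the fibers of the forgetful map $\oM(3,n)\to\oM(3,n-1)$ are rationally chain connected (Corollary~\ref{cor:forget}).

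The space $\oM(r,n)$ is by definition a toric Hilbert scheme \cite{HS04}, so (1) is an analogue of Hartshorne's connectedness theorem \cite{Har66}. No such theorem holds for toric Hilbert schemes in general \cite{San05a}. The closest earlier results concern products of two simplices. Their triangulations are connected by flips if one factor is a triangle (Santos \cite{San05b}) or a tetrahedron (Liu \cite{Liu16}), but not always if one factor is a $4$-simplex (Liu \cite{Liu18}). Triangulations account only for a special class of stable arrangements, and Theorem~\ref{thm:lines} implies Santos' theorem. For the same reason, Liu's example prevents Theorem~\ref{thm:lines} from extending to $\oM(5,n)$, see Remark~\ref{rem:higher}. For Lafforgue's spaces, however, no restriction on the rank is needed.

\begin{theorem}\label{thm:laf}
Properties \textup{(1)--(3)} hold for $X=\oO(r,n)$, for all $r$ and $n$.
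\end{theorem}

The idea of both proofs is to rotate the $b$-th hyperplane in the pencil that it spans with the $a$-th one, until the two collide. Repeating this for suitable pairs $(a,b)$ brings every arrangement to one and the same arrangement, which plays the role of the lexicographic ideal in the Hilbert scheme. On a reducible variety the rotation has to pass through the irreducible components in some order. We record this order, together with the relative speeds of rotation, by a Losev--Manin chain of rational curves \cite{LM00}, and call the result a \emph{sweep}. In \S\ref{sec:sweeps} we show that a sweep produces a chain of rational curves in the moduli space. In \S\ref{sec:top} we explain how (1)--(3) follow if sweeps exist in families.

The main issue is whether a sweep exists at all. On Lafforgue's spaces it is provided by toric geometry (\S\ref{sec:laf}). A general point of an extra component of $\oM(3,n)$, on the other hand, may have a non-regular matroid tiling, or components glued with nontrivial monodromy. In \S\ref{sec:lines} we show that neither obstructs a sweep. For this we study the components on which four given lines are in general position. They are the counterparts, for arrangements that need not be smoothable, of the stable lattices of \cite{GP91,KT06} (see also \cite[\S6]{ST22}). The use of an acyclicity property special to rank three is familiar from pseudoline arrangements and their extension spaces \cite{SZ93}.

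\tableofcontents

\section{A lemma on matroid polytopes}\label{sec:matroid}

Let $[n]=\{1,\ldots,n\}$ and let $\Delta=\{x\in[0,1]^n\mid\sum x_i=r\}$ be the hypersimplex. We identify its vertices with $r$-subsets of $[n]$. We write $aI$ for $\{a\}\cup I$ and $x(S)$ for $\sum_{i\in S}x_i$.

A \emph{base polytope} is a lattice polytope in $\bR^n$ whose edges are parallel to vectors $e_i-e_j$. The base polytopes contained in $\Delta$ are the matroid polytopes \cite{GGMS87}. We use the following standard facts \cite{Edm70,Fuj05}. A base polytope is cut out, in a hyperplane $x([n])=\mathrm{const}$, by inequalities $x(S)\le c_S$ with $c_S\in\mathbb{Z}$. Base polytopes are preserved by Minkowski sums, by $x\mapsto-x$, and by nonempty intersections with $[0,1]^n$. Finally, the intersection of two base polytopes has integral vertices (Edmonds' intersection theorem).

Fix distinct $a,b\in[n]$. We think of $v=e_b-e_a$ as pointing up, and call a line or a polytope \emph{vertical} if $v$ is parallel to its affine span. Let $\cV$ be the set of $(r-1)$-subsets of $[n]\setminus\{a,b\}$. The vertical edges of $\Delta$ are
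$$\varepsilon_I=[aI,bI],\qquad I\in\cV.$$
The \emph{shadow} of a polytope $F\subseteq\Delta$ is $F^\uparrow=(F+\bR_{\ge0}v)\cap\Delta$.

\begin{lemma}\label{lem:matroid}
Let $F,G\subseteq\Delta$ be matroid polytopes.
\begin{enumerate}
\item If $\xi\in F$ and $\xi+tv\in G$ for some $t>0$, then there exists $I\in\cV$ with $aI\in F$ and $bI\in G$. In particular, $F$ is vertical if and only if it contains some $\varepsilon_I$.
\item $F^\uparrow$ is a matroid polytope. Its vertices are the vertices of $F$ and the $bI$ with $aI\in F$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The base polytope $G-F$ contains $tv$, and $0<t\le1$. Since $v(S)\in\{0,\pm1\}$, an inequality $tv(S)\le c_S$ with $c_S\in\mathbb{Z}$ implies $v(S)\le c_S$. So $v\in G-F$. Thus $(F+v)\cap G$ is nonempty and contains a lattice point, which must be of the form $bI$ with $aI\in F$.

(2) The polytope $F^\uparrow=(F+[0,v])\cap[0,1]^n$ is a base polytope and contains the listed vertices. If a vertex of $F^\uparrow$ is not in $F$, apply (1) with this vertex as $G$.
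\end{proof}

\section{Broken orbits and their moduli spaces}\label{sec:broken}

The torus $T=(\bC^*)^n$ acts on $\bP=\bP(\bigwedge^r\bC^n)\supseteq G(r,n)$. For $L\in\bP$, let $P(L)\subseteq\Delta$ be the convex hull of the vertices $B$ with $p_B(L)\ne0$. For a face $F$ of $P(L)$, the \emph{truncation} $L|_F$ is obtained by setting the coordinates outside $F$ to zero. The orbits in $\overline{TL}$ are the orbits of these truncations. For $\xi\in P(L)$, we denote by $L[\xi]$ the orbit of the truncation to the smallest face containing $\xi$.

\begin{definition}
A \emph{broken orbit} is a closed subset $Y\subseteq\bP$ consisting of finitely many $T$-orbits, such that $P(L)$ is a matroid polytope for all $L\in Y$, and every $\xi\in\Delta$ lies in the relative interior of the polytope of exactly one orbit. We call this the orbit \emph{over} $\xi$.
\end{definition}

The polytopes $P(L)$, $L\in Y$, form a polyhedral subdivision of $\Delta$, the \emph{tiling} of $Y$. We call them the \emph{faces} of $Y$, and those of dimension $n-1$ its \emph{cells}. The orbit with polytope $F$ is denoted by $O_F$. The orbits $O_P$, for $P$ a cell, are dense in $Y$.

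By definition \cite[\S3.3]{HKT06}, $\oM(r,n)$ is the projective scheme parametrizing $T$-invariant subschemes of the cone over $G(r,n)$ whose coordinate ring contains each weight of the Pl\"ucker algebra exactly once.

\begin{lemma}\label{lem:points}
The points of $\oM(r,n)$ correspond bijectively to the broken orbits in $G(r,n)$.
\end{lemma}

\begin{proof}
By \cite[\S3.3]{HKT06}, each point gives a reduced stable toric variety associated with a matroid tiling, hence a broken orbit. Conversely, let $Y$ be a broken orbit, let $m$ be a lattice point of $k\Delta$, and let $O_F$ be the orbit over $m/k$. A polynomial of weight $m$ vanishes at $L\in Y$ unless $F\subseteq P(L)$, and in that case its value depends only on $L|_F$. So the weight $m$ part of the coordinate ring of $Y$ is detected on the single orbit $O_F$ and has dimension at most one. It is nonzero because $m$ is a sum of $k$ vertices of $F$ \cite{Whi77}.
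\end{proof}

Next we recall Lafforgue's space, following \cite[\S2]{KT06}. Let $\overline{\cA}$ be the normalization of the Chow quotient $\bP/\!/T$. It is the projective toric variety of the secondary fan of $\Delta$ \cite{KSZ91}, and its torus $\cA_0$ parametrizes orbits $TL$ with $P(L)=\Delta$. A point $x\in\overline{\cA}$ determines a cycle, whose components are orbit closures corresponding to the maximal polytopes of a regular subdivision of $\Delta$. Only finitely many points have the same cycle. Let $Y_x$ be its support. The subdivision consists of matroid polytopes over an open toric subvariety $\cA\subseteq\overline{\cA}$. There the cycle is reduced and $Y_x$ is a broken orbit. Lafforgue's space is the projective scheme with underlying set
$$\oO(r,n)=\{x\in\cA\mid Y_x\subseteq G(r,n)\}.$$

We also write $Y_x$ for the broken orbit of $x\in\oM(r,n)$. On both $\oM(r,n)$ and $\overline{\cA}$, the sets $Y_x$ are the supports of an algebraic family of cycles, so they vary continuously in the Hausdorff metric.

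\begin{remark}\label{rem:maximal}
If $x$ lies in $\oM(r,n)$ or $\overline{\cA}$ and $Y_x$ contains a broken orbit $Y$, then $Y_x=Y$. Indeed, the components of $Y$ are components of $Y_x$, and their polytopes already cover $\Delta$.
\end{remark}

\section{Sweeps by Losev--Manin chains}\label{sec:sweeps}

We keep the notation of \S\ref{sec:matroid}. The \emph{Losev--Manin space} $\LM$ with markings $\cV$ is the projective toric variety of the braid fan in $\bR^{\cV}/\bR$ \cite{LM00}. A point of $\LM$ is given by an ordered partition $\cV=\cV_1\sqcup\cdots\sqcup\cV_m$ and a vector $(c_I)\in(\bC^*)^{\cV}$, up to rescaling each block. We write $h(I)=j$ if $I\in\cV_j$. The corresponding \emph{chain} $\Gamma\subseteq(\bP^1)^{\cV}$ is the union of the curves
$$\Gamma_j^\circ=\{z\mid z_I=0\text{ if }h(I)<j,\ \ z_I=sc_I\text{ if }h(I)=j,\ \ z_I=\infty\text{ if }h(I)>j;\ \ s\in\bC^*\}$$
and of the points $\nu_0,\ldots,\nu_m$, where $\nu_j$ has coordinates $0$ for $h(I)\le j$ and $\infty$ for $h(I)>j$. The closure of $\Gamma_j^\circ$ is a $\bP^1$ joining $\nu_{j-1}$ to $\nu_j$. We denote subchains by $[\nu_i,\nu_j]$, and the two ends by $\boldsymbol{\infty}=\nu_0$ and $\mathbf{0}=\nu_m$. The chains form a flat family of nodal curves over $\LM$. For each $I$, the coordinate $z_I$ identifies the open subset $z_I\ne0,\infty$ of this family with $\LM\times\bC^*$.

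Let $p_{aI}$ and $p_{bI}$ be the coefficients of $e_a\wedge e_I$ and $e_b\wedge e_I$. For $L\in\bP$, put
$$\phi_I(L)=p_{aI}(L)/p_{bI}(L)\in\bP^1,$$
which is defined unless both coordinates vanish. For $z\in(\bP^1)^{\cV}$, consider the linear subspace
$$\Lambda_z=\{L\in\bP\mid\phi_I(L)=z_I\text{ whenever }\phi_I(L)\text{ is defined}\}.$$
An element $t\in T$ multiplies each $\phi_I$ by $t_a/t_b$. So $\Lambda_z$ is invariant under $T'=\{t\in T\mid t_a=t_b\}$.

\begin{definition}
A chain $\Gamma$ \emph{sweeps} a broken orbit $Y$ if $Y\subseteq\bigcup_{z\in\Gamma}\Lambda_z$.
\end{definition}

\begin{remark}\label{rem:criterion}
By compactness of $(\bP^1)^{\cV}$, this condition is preserved under Hausdorff limits of pairs $(Y,\Gamma)$. The union on the right is closed and $T$-invariant, so it suffices to test one point $L\in O_P$ for every cell $P$. Every cell contains a vertical edge by Lemma~\ref{lem:matroid}. Thus $\Gamma$ sweeps $Y$ if and only if the following hold for every cell $P$:
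\begin{itemize}
\item[(S1)] The sets $I$ with $\varepsilon_I\subseteq P$ lie in one block $\cV_{h(P)}$, and $\phi_I(L)/c_I$ is the same for all of them.
\item[(S2)] If $aI\in P$ and $bI\notin P$, then $h(I)>h(P)$. If $bI\in P$ and $aI\notin P$, then $h(I)<h(P)$.
\end{itemize}
\end{remark}

\begin{lemma}\label{lem:wall}
Suppose $\Gamma$ sweeps $Y$. For a face $F$ of $Y$, let $J(F)=\{z\in\Gamma\mid O_F\cap\Lambda_z\ne\emptyset\}$.
\begin{enumerate}
\item If $\varepsilon_I\subseteq F$, then $J(F)=\Gamma^\circ_{h(I)}$. If $F$ is not vertical, then $J(F)=[\nu_i,\nu_j]$ for some $i\le j$. In both cases, $O_F\cap\Lambda_z$ is a single $T'$-orbit for $z\in J(F)$.
\item Take a vertical line meeting $\Delta$, and list the faces whose relative interiors it meets, from the bottom to the top. This list has the form $F_0,G_1,F_1,\ldots,G_k,F_k$, where the $G_i$ are vertical and the $F_i$ are not. The sets $J(F_0),J(G_1),\ldots,J(F_k)$ partition $\Gamma$ into consecutive pieces, from $\boldsymbol{\infty}$ to $\mathbf{0}$.
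\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\varepsilon_I\subseteq F$, then $L\in O_F$ lies in $\Lambda_z$ precisely for the unique $z\in\Gamma$ with $z_I=\phi_I(L)$. The claims follow from the action of $T$ on $\phi_I$. If $F$ is not vertical, the condition $L\in\Lambda_z$ says that $z_I=\infty$ when $aI\in F$ and $z_I=0$ when $bI\in F$. It does not depend on $L\in O_F$ and defines a subchain, which is nonempty because $\Gamma$ sweeps $Y$. There is an integral linear function constant on $F$ and nonzero on $v$. So $t_a/t_b$ takes all values in $\bC^*$ on the stabilizer of $L$, and $O_F=T'L$.

(2) The line meets the relative interior of a listed face in an open interval if the face is vertical, and in a point otherwise. This gives the form of the list and shows that $F_{i-1}$ and $F_i$ are faces of $G_i$. Let $J(G_i)=\Gamma_j^\circ$. Since $O_{F_{i-1}}\subseteq\overline{O_{G_i}}$, the subchain $J(F_{i-1})$ meets the closure of $\Gamma_j^\circ$. By Lemma~\ref{lem:matroid}, there is an $I$ with $aI\in F_{i-1}$ and $bI\in G_i$. Then $h(I)=j$, and $z_I=\infty$ on $J(F_{i-1})$. Therefore $J(F_{i-1})$ ends exactly at $\nu_{j-1}$. Likewise, $J(F_i)$ starts exactly at $\nu_j$. Finally, $F_0$ lies in one of the facets $x_b=0$ and $x_a=1$, so it contains no $bI$, and $\boldsymbol{\infty}\in J(F_0)$. Similarly $\mathbf{0}\in J(F_k)$.
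\end{proof}

We can now carry out the rotation. Let $u_s\in\mathrm{GL}_n$ send $e_a$ to $e_a+se_b$ and fix the other basis vectors. It replaces $p_{bI}$ by $p_{bI}+sp_{aI}$ and does not change the other coordinates on $\bP$. It commutes with $T'$ and preserves $G(r,n)$. Put $u=u_1$, and let $\Gamma^*\subseteq\Gamma$ be the complement of the finitely many smooth points at which some $z_I$ equals $-1$.

\begin{definition}\label{def:move}
Suppose $\Gamma$ sweeps $Y$, and let $z\in\Gamma^*$. Let $\nu$ be the last of the points $\nu_0,\ldots,\nu_m$ which precedes or equals $z$. Define
$$W=Y\cap\Lambda_z,\qquad Y^-=Y\cap\bigcup_{z'\in[\nu_0,\nu]}\Lambda_{z'},\qquad Y(z)=Y^-\cup\overline{T\,u(W)}.$$
A face $F$ is a \emph{wall face} if $O_F$ meets $W$.
\end{definition}

In other words, we keep the part of the tiling below the wall and fill the rest of $\Delta$ with the shadows of the wall faces.

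\begin{proposition}\label{prop:move}
$Y(z)$ is a broken orbit. It lies in $G(r,n)$ if $Y$ does, and $Y(\mathbf{0})=Y$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:wall}, $W$ consists of one $T'$-orbit for each wall face $F$. Let $L\in W\cap O_F$. Since $z_I\ne-1$, there is no cancellation in $p_{bI}(L)+p_{aI}(L)$. So $P(uL)=F^\uparrow$ by Lemma~\ref{lem:matroid}. Thus $Y(z)$ is closed and consists of finitely many orbits, all with matroid polytopes.

Fix $\xi\in\Delta$ and consider the vertical line through $\xi$. By Lemma~\ref{lem:wall}, it meets the relative interior of exactly one wall face $F$. Let $\xi^*$ be the lowest point of $F$ on this line, and fix $L\in W\cap O_F$. The same lemma shows that the orbit of $Y$ over $\xi$ belongs to $Y^-$ if and only if $\xi$ is at or below $\xi^*$.

We claim that $\overline{Tu(W)}$ has an orbit over $\xi$ if and only if $\xi$ is at or above $\xi^*$, and that this orbit can only be $(uL)[\xi]$. If $\xi$ is at or above $\xi^*$, then $\xi\in F^\uparrow$, so this orbit exists. Conversely, let $L'\in W$ and $\xi\in P(uL')$. Let $\pi$ be the projection along $v$. Choose an integral linear function $\ell$ with $\ell(v)=0$ whose minimum on $\pi(P(L'))$ is attained exactly on the smallest face containing $\pi(\xi)$. It defines a one-parameter subgroup of $T'$, and we let $L''\in W$ be the limit of $L'$ under it. The relative interior of $P(L'')$ meets our line, so $L''\in T'L$. As $u$ commutes with $T'$, the point $uL''$ is the truncation of $uL'$ to its $\ell$-minimal face, which contains $\xi$. Hence $\xi\in F^\uparrow$ and $(uL')[\xi]=(uL)[\xi]$, as claimed.

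It remains to compare the two orbits over $\xi^*$. Let $F^*$ be the smallest face of $F$ containing $\xi^*$. There is a linear function $\ell$ with $\ell(v)>0$ whose minimum on $F$ is attained exactly on $F^*$. Indeed, if $F$ is not vertical, then $F^*=F$ and we take $\ell$ constant on $F$. If $F$ is vertical, then any $\ell$ defining $F^*$ works, since $\xi^*+tv\in F\setminus F^*$ for small $t>0$. The only coordinates of $L$ changed by $u$ are the $p_{bI}$ with $aI\in F$, and $\ell(bI)>\ell(aI)$. So $L$ and $uL$ have the same truncation to their $\ell$-minimal faces, that is, $(uL)[\xi^*]=L[\xi^*]$.

This proves that $Y(z)$ is a broken orbit. The second assertion is clear. For $z=\mathbf{0}$ we have $Y^-=Y$, which gives the third.
\end{proof}

\begin{lemma}\label{lem:continuity}
Suppose that $\Gamma_k$ sweeps $Y_k$ for $k\ge1$ and that $\Gamma$ sweeps $Y$. Let $z^k\in\Gamma_k^*$ converge to $z\in\Gamma^*$. If $Y_k\to Y$ and $Y_k(z^k)\to Y'$ in the Hausdorff metric, then $Y(z)\subseteq Y'$.
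\end{lemma}

\begin{proof}
The limit $Y'$ is closed and $T$-invariant. It suffices to show that it contains $u(W)$ and every orbit $O_P\subseteq Y^-$ with $P$ a cell.

Let $F$ be a wall face and let $\eta$ be a point in the relative interior of $\pi(F)$. The moment map $\mu\colon\bP\to\pi(\Delta)$ of $T'$ sends each orbit $T'L$ onto the relative interior of $\pi(P(L))$. By Lemma~\ref{lem:wall}, there are points $L_k\in Y_k\cap\Lambda_{z^k}$ with $\mu(L_k)=\eta$. A subsequence converges to some $L\in W$ with $\mu(L)=\eta$, and $L\in O_F$ by Lemma~\ref{lem:wall} again. Thus $uL=\lim uL_k\in Y'$, and so $u(W\cap O_F)=T'uL\subseteq Y'$.

Now let $P$ be a cell with $O_P\subseteq Y^-$, and choose $L\in O_P$ and $\varepsilon_I\subseteq P$. Then $z_I=0$. Choose $L_k\in Y_k$ converging to $L$. For large $k$, the number $s_k=z^k_I/\phi_I(L_k)$ is defined, and $s_k\to0$. We claim that $u_{s_k}L_k\in Y_k(z^k)$. If $s_k=0$, then $L_k\in Y_k^-$. Otherwise take $t\in T$ with $t_a/t_b=s_k$. Then $tL_k\in Y_k\cap\Lambda_{z^k}$ and $u_{s_k}=t^{-1}ut$. This proves the claim, and $L=\lim u_{s_k}L_k\in Y'$.
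\end{proof}

Finally, we look at the other end of the chain. The broken orbit
$$\tau_{ab}Y:=Y(\boldsymbol{\infty})$$
does not depend on the choice of $\Gamma$. Let $\theta_{ab}(\xi)$ be the lowest point of $\Delta$ on the vertical line through $\xi$. By the proof of Proposition~\ref{prop:move}, the orbit of $\tau_{ab}Y$ over $\xi$ is $(uL)[\xi]$, where $L$ is any point in the orbit of $Y$ over $\theta_{ab}(\xi)$.

\begin{lemma}\label{lem:constant}
Let $\tau_1,\ldots,\tau_N$ be the operations $\tau_{ab}$ with $a\le r<b$, in a fixed order. Then the broken orbit $\tau_N\cdots\tau_1Y$ is the same for all $Y$ for which it is defined.
\end{lemma}

\begin{proof}
Its orbit over $\xi$ is determined by $\xi$ and by the orbit of $Y$ over $\theta_1\cdots\theta_N(\xi)$. After applying $\theta_{ab}$, we have $x_a=1$ or $x_b=0$. This persists, because the maps $\theta_i$ never decrease the first $r$ coordinates and never increase the others. Hence $\theta_1\cdots\theta_N(\xi)$ is the vertex $[r]$. The orbit over this vertex is a coordinate point of $\bP$, independently of $Y$.
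\end{proof}

\section{Families of sweeps and topology}\label{sec:top}

In this section varieties are reduced but may be reducible. We call a map from a variety to a complete variety \emph{algebraic} if it is continuous in the classical topology and its graph is Zariski closed. The graph is then homeomorphic to the source. So an algebraic map induces a morphism of mixed Hodge structures \cite{Del74}, and its restriction to a smooth curve is a morphism.

We write $\Gr^0H^*(X)=H^*(X,\bC)/F^1$, and similarly for relative and compactly supported cohomology. This operation preserves long exact sequences and the K\"unneth formula, since all Hodge types that occur are nonnegative. We call a complete variety $Z$ \emph{acyclic} if $\Gr^0H^*(Z)$ is one-dimensional and concentrated in degree $0$. In particular, $Z$ is then nonempty and connected. A chain of $\bP^1$'s is an example.

\begin{definition}\label{def:homotopy}
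Let $X$ be a projective variety and let $\tau\colon X\to X$ be a map. An \emph{$\LM$-homotopy} for $\tau$ consists of a complete variety $\cL$, morphisms $f\colon\cL\to X$ and $\cL\to\LM$, and an algebraic map $\ev\colon\cC^*\to X$. Here $\cC\to\cL$ is the pullback of the family of chains, and $\cC^*\subseteq\cC$ is the open subset where all $z_I\ne-1$. We require the following.
\begin{itemize}
\item[(H1)] $X$ is a finite disjoint union of locally closed subvarieties $S$, each admitting a bijective $S$-morphism $f^{-1}(S)\to S\times Z_S$ with $Z_S$ acyclic.
\item[(H2)] $\ev(\lambda,\mathbf{0})=f(\lambda)$ and $\ev(\lambda,\boldsymbol{\infty})=\tau(f(\lambda))$ for all $\lambda\in\cL$.
\end{itemize}
\end{definition}

The morphisms in (H1) are proper, hence homeomorphisms. Thus $f$ is a proper surjection with connected fibers, and $\tau$ is algebraic by (H2).

\begin{proposition}\label{prop:top}
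Suppose that $\tau_1,\ldots,\tau_N\colon X\to X$ admit $\LM$-homotopies and that $\tau_N\circ\cdots\circ\tau_1$ is constant. Then $X$ has properties \textup{(1)--(3)} of Theorem~\ref{thm:lines}.
\end{proposition}

\begin{proof}
Let $\tau$ be one of the $\tau_i$, and let $\Gamma_\lambda$ be the chain over $\lambda\in\cL$.

(1) Since $X$ is projective, the restriction of $\ev$ to $\Gamma_\lambda^*$ extends to $\Gamma_\lambda$. So every $x\in X$ is joined to $\tau(x)$ by a chain of rational curves. By iteration, it is joined to the value of the constant map.

(2) Let $E\to X$ be a covering space. It suffices to show that $E\cong\tau^*E$, for then $E$ is pulled back by a constant map and is trivial. The map $\ev|_{\Gamma_\lambda^*}$ extends to the simply connected space $\Gamma_\lambda$. Therefore transport along a path from $\mathbf{0}$ to $\boldsymbol{\infty}$ in $\Gamma_\lambda^*$ gives a bijection
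$$g_\lambda\colon E_{f(\lambda)}\to E_{\tau(f(\lambda))}$$
which is independent of the path.

We check that $g_\lambda$ is continuous in $\lambda$. Locally, $\cC^*\to\cL$ is a product with a disk or a family of the form $xy=t$, where $t$ is a function on $\cL$. So every point has arbitrarily small neighborhoods whose fibers over $\cL$ are path connected. Cover a path in $\Gamma_\lambda^*$ by a sequence $U_1,\ldots,U_k$ of such neighborhoods, with $\ev^*E$ trivial on each of them, and with a smooth point of $\Gamma_\lambda^*$ in each $U_i\cap U_{i+1}$. Extend these points to local sections of $\cC^*\to\cL$. For $\lambda'$ near $\lambda$, we can compute $g_{\lambda'}$ along a path which goes from one section to the next inside the sets $U_i$. This uses the same trivializations, which proves continuity.

By continuity, $g_\lambda$ is constant on the connected fibers of $f$. Since $f$ is a topological quotient map, $g$ descends to an isomorphism $E\cong\tau^*E$.

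(3) By (H1) and the K\"unneth formula, $\Gr^0H_c^*(S)\to\Gr^0H_c^*(f^{-1}(S))$ is an isomorphism. The same holds for any locally closed subset of $S$. Noetherian induction and the five lemma show that $f^*\colon\Gr^0H^*(X)\to\Gr^0H^*(\cL)$ is an isomorphism. This argument also applies to $\cC\to\cL$, because the family of chains is a product over each torus orbit of $\LM$.

We pass from $\cC$ to $\cC^*$ by removing the sections $D_I=\{z_I=-1\}$ one at a time. A Zariski neighborhood of $D_I$ is $\cL\times\bC^*$. So for every Zariski open $U\subseteq\cC$, excision gives
$$H^i(U,U\setminus D_I)\cong H^{i-2}(U\cap D_I)(-1),$$
and $\Gr^0$ of the right hand side vanishes. It follows that the projection $\cC^*\to\cL$ induces an isomorphism on $\Gr^0H^*$. Its two sections $\mathbf{0}$ and $\boldsymbol{\infty}$ therefore induce the same map. By (H2) we get $f^*=f^*\tau^*$, so $\tau^*$ is the identity of $\Gr^0H^*(X)$. Thus a constant map induces the identity, and $\Gr^0H^i(X)=0$ for $i>0$.
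\end{proof}

In both applications, (H1) will come from the next lemma.

\begin{lemma}\label{lem:acyclic}
Let $Z$ be a complete union of torus orbits in a toric variety. If the relative interiors of the corresponding cones partition a nonempty open convex cone, then $Z$ is acyclic.
\end{lemma}

\begin{proof}
Let $T_c$ be the compact torus. For an orbit $O\cong(\bC^*)^k$ we have $O/T_c\cong\bR^k$, and the pullback $H_c^*(O/T_c,\bC)\to\Gr^0H_c^*(O)$ is an isomorphism. By the five lemma, $H^*(Z/T_c,\bC)\cong\Gr^0H^*(Z)$. The space $Z/T_c$ is the cell complex dual to the given subdivision of the open cone. It is homotopy equivalent to this cone, hence contractible.
\end{proof}

\section{Sweeps on Lafforgue's spaces}\label{sec:laf}

We construct the homotopy over the ambient toric variety $\cA$ and then restrict it.

\begin{proof}[Proof of Theorem~\ref{thm:laf}]
Fix $a\ne b$. The functions $\phi_I$ define a monomial map from $\cA_0$ to the torus of $\LM$. Let $\cL_\cA$ be the normalization of the closure of its graph in $\cA\times\LM$. Then $f\colon\cL_\cA\to\cA$ is a proper birational toric morphism. The preimage of the orbit $S$ of a cone $\sigma$ is $S\times Z_S$, where the orbits of $Z_S$ correspond to the cones subdividing the relative interior of $\sigma$. So $Z_S$ is acyclic by Lemma~\ref{lem:acyclic}.

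Over a point $[L]\in\cA_0$, the chain is the closure of $\bC^*\cdot(\phi_I(L))$, and it sweeps $\overline{TL}$. By Remark~\ref{rem:criterion}, $\Gamma_\lambda$ sweeps $Y_{f(\lambda)}$ for every $\lambda\in\cL_\cA$.

The family of chains $\cC_\cA\to\cL_\cA$ is a flat family of nodal curves over a normal variety, with smooth generic fiber. So $\cC^*_\cA$ is normal and irreducible. Consider the dense open subset where $\lambda=[L]\in\cA_0$ and $z=(s\phi_I(L))$ with $s\in\bC^*$. There $Y_{f(\lambda)}(z)=\overline{Tu_sL}$, and $(\lambda,z)\mapsto[u_sL]$ is a morphism to $\cA_0$. Take the closure of its graph in $\cC_\cA^*\times\overline{\cA}$. If $(\lambda,z,x)$ is a point of this closure, then
$$Y_x=Y_{f(\lambda)}(z)$$
by Lemma~\ref{lem:continuity} and Remark~\ref{rem:maximal}. In particular $x\in\cA$, and only finitely many $x$ lie over $(\lambda,z)$. By Zariski's Main Theorem, the closure is the graph of a morphism $\ev\colon\cC^*_\cA\to\cA$.

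We have $\ev(\lambda,\mathbf{0})=f(\lambda)$ over $\cA_0$, where $Y_x$ determines $x$, and hence everywhere. The map $\lambda\mapsto\ev(\lambda,\boldsymbol{\infty})$ takes finitely many values on each fiber of $f$. These fibers are connected, so it descends to a continuous map $\tau_{ab}\colon\cA\to\cA$ with $Y_{\tau_{ab}(x)}=\tau_{ab}Y_x$. By Lemma~\ref{lem:constant}, the composition of the maps $\tau_{ab}$ with $a\le r<b$ has finite image. It is constant because $\cA$ is connected.

Now let $X=\oO(r,n)$ and $\cL=f^{-1}(X)$, with their reduced structures. By Proposition~\ref{prop:move}, $\ev$ maps $\cC^*$ into $X$. This gives an $\LM$-homotopy for each $\tau_{ab}|_X$, and Proposition~\ref{prop:top} applies.
\end{proof}

\section{Stable cells and the space \texorpdfstring{$\oM(3,n)$}{M(3,n)}}\label{sec:lines}

From now on $r=3$. Most of this section is devoted to the following statement.

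\begin{theorem}\label{thm:exist}
For all $a\ne b$, every broken orbit $Y\subseteq G(3,n)$ is swept by some chain.
\end{theorem}

The elements of $\cV$ are now pairs $ij$ in $[n]\setminus\{a,b\}$. For a cell $P$, we view $L\in O_P$ as a configuration of $n$ points in $\bP^2$, not necessarily distinct, whose matroid is connected. So it makes sense to say that points coincide, or are collinear, \emph{in $P$}. We have $\varepsilon_{ij}\subseteq P$ if and only if $i$ and $j$ span a line avoiding $a$ and $b$.

\begin{lemma}\label{lem:stable}
For each $ij\in\cV$, there is a unique cell $P_{ij}$ in which $a,b,i,j$ are in general position. We call it the \emph{stable cell} of $ij$.
\end{lemma}

\begin{proof}
The face of $\Delta$ with vertices $abi$, $abj$, $aij$, $bij$ is a simplex. So it is not subdivided and lies in some cell. If it were in two cells, it would be in an interior facet of the tiling. Such a facet lies in a hyperplane $x(A)=1$. Summing this equation over the four vertices gives $3\,|A\cap\{a,b,i,j\}|=4$, which is absurd.
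\end{proof}

Although $Y$ need not be smoothable, its restriction to a facet $x_i=1$ is a point of $\oM(2,n-1)=\overline{\mathrm{M}}_{0,n-1}$ \cite{Kap93,HKT06}. So this restriction is the limit of the orbit closure of a configuration $L_i(t)$ of $n-1$ distinct points of $\bP^1$ over $K=\bC((t))$. We fix one such configuration for every $i\in[n]$, without any compatibility between them. Passing to the limit in a binomial equation gives:
\begin{itemize}
\item[$(*)$] Let $m,m'$ be monomials of the same weight in the coordinates $p_B$ with $i\in B$. If they do not both vanish at $L\in Y$, then $m(L)/m'(L)$ is the value at $t=0$ of $m(L_i(t))/m'(L_i(t))$.
\end{itemize}

For $i\ne a,b$, define $\rho(ij,ik)\in\bP^1$ to be the value at $t=0$ of the cross-ratio $\phi_{ij}/\phi_{ik}$ of $L_i(t)$. Then
\begin{equation}\label{eq:trans}
\rho(ij,ik)\,\rho(ik,il)=\rho(ij,il)\quad\text{if both factors are finite.}
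\end{equation}
By $(*)$, we have $\rho(ij,ik)=\phi_{ij}(L)/\phi_{ik}(L)$ for every $L\in Y$ at which both terms are defined, unless they are both $0$ or both $\infty$.

In $L_a(t)$, put $b$ at infinity and let $\alpha_i\in K$ be the coordinates of the other points. Define $\beta_i\in K$ in the same way from $L_b(t)$, with $a$ at infinity. Let
$$\delta_a(ij)=\val(\alpha_i-\alpha_j),\qquad\delta_b(ij)=\val(\beta_i-\beta_j).$$

\begin{lemma}\label{lem:read}
If $P_I=P_J$, then $\delta_a(I)=\delta_a(J)$ and $\delta_b(I)=\delta_b(J)$. Moreover, let $i,j,k\ne a,b$ be distinct, and let $\alpha,\beta\in\bP^1$ be the values at $t=0$ of
$$\frac{\alpha_k-\alpha_i}{\alpha_j-\alpha_i}\quad\text{and}\quad\frac{\beta_k-\beta_i}{\beta_j-\beta_i}.$$
\begin{enumerate}
\item If $\alpha,\beta\in\bC^*$, then $P_{ik}=P_{ij}$.
\item If $\alpha=\beta=0$, then $k$ coincides with $i$ in $P_{ij}$.
\item The point $k$ is on the line $ab$ in $P_{ij}$ if and only if $\alpha=\infty$ or $\beta=\infty$.
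\item Unless $\alpha=\beta=0$ or $\alpha=\beta=\infty$, we have $\rho(ij,ik)=\beta/\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I=ij$ and $J=i'j'$. The ratio $p_{aij}p_{abi'}p_{abj'}/p_{ai'j'}p_{abi}p_{abj}$ equals $(\alpha_i-\alpha_j)/(\alpha_{i'}-\alpha_{j'})$ at $L_a(t)$, and it is finite and nonzero on $O_{P_I}$. So $\delta_a(I)=\delta_a(J)$ by $(*)$, and similarly for $\delta_b$.

For the other statements, choose coordinates in $P_{ij}$ such that
$$a=[1:0:0],\quad b=[0:1:0],\quad i=[0:0:1],\quad j=[1:1:1],\quad k=[y_1:y_2:y_3].$$
By $(*)$, we have $y_2=\alpha y_3$ and $y_1=\beta y_3$, where an infinite coefficient means that $y_3=0$. Also, $\rho(ij,ik)=y_1/y_2$ unless $y_1=y_2=0$. Since the $y$'s are not all zero, (1)--(4) follow.
\end{proof}

\begin{definition}
A \emph{walk} in $\cV$ is a sequence of steps of the following two kinds.
\begin{itemize}
\item A \emph{pivot} $ij\to ik$, where $j\ne k$ and $\rho(ij,ik)\ne\infty$. Its weight is $\rho(ij,ik)$.
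\item A \emph{jump} $I\rightsquigarrow J$, where $P_I=P_J$. Its weight is $\phi_I(L)/\phi_J(L)$ for $L\in O_{P_I}$.
\end{itemize}
The weight of a walk is the product of the weights of its steps.
\end{definition}

The next lemma excludes at once the two obstructions to a sweep: a closed walk of weight zero (a cycle in the order) and a closed walk of weight in $\bC^*\setminus\{1\}$ (monodromy).

\begin{lemma}\label{lem:cycle}
Every closed walk has weight $1$.
\end{lemma}

\begin{proof}
Take a counterexample with as few pivots as possible. Consecutive jumps combine to a single jump of the same total weight, so there is at least one pivot. To each pivot $ij\to ik$ attach $\alpha,\beta$ as in Lemma~\ref{lem:read}. Call it \emph{outward} if $\alpha=\beta=\infty$ and \emph{inward} if $\alpha=\beta=0$.

Consider a pivot of neither kind. If $\alpha,\beta\in\bC^*$, it could be replaced by a jump of the same weight, contradicting minimality. So $\rho(ij,ik)=\beta/\alpha$ is $0$ or $\infty$, and it is $0$ by the definition of a pivot. This means that $\delta_a-\delta_b$ strictly decreases along the pivot. As $\delta_a-\delta_b$ is constant along jumps and the walk is closed, some pivot is outward or inward. This pivot changes $\delta_a$, so it is not the only pivot.

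Suppose that $ij\to ik$ is outward. Together with the previous pivot and a possibly trivial jump, it forms a segment
\begin{equation}\label{eq:segment}
i'l\to i'j'\rightsquigarrow ij\to ik
\end{equation}
of the closed walk. Let $P=P_{ij}=P_{i'j'}$ and $L\in O_P$. In $P$, the point $k$ is on the line $ab$, while $i$, $i'$, and $j'$ are not. In particular $k\ne i',j'$. The lines $ik$ and $i'k$ meet $ab$ at the same point, so $\phi_{ik}(L)$ and $\phi_{i'k}(L)$ are defined and equal. Hence
\begin{equation}\label{eq:swap}
\rho(i'j',i'k)=\frac{\phi_{i'j'}(L)}{\phi_{ij}(L)}\,\rho(ij,ik).
\end{equation}

We claim that there is a jump $i'k\rightsquigarrow ik$ of weight $1$. We may assume $i'\ne i$. As $i'$ is not on $ab$ in $P$, Lemma~\ref{lem:read}(3) gives $\delta_a(ii')\ge\delta_a(ij)$, and $\delta_a(ij)>\delta_a(ik)$ because the pivot is outward. The same inequalities hold for $\delta_b$. By Lemma~\ref{lem:read}(2), $i'$ coincides with $i$ in $P_{ik}$. So $P_{i'k}=P_{ik}$, and $\phi_{i'k}=\phi_{ik}$ there, as claimed.

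By \eqref{eq:swap}, the segment \eqref{eq:segment} can be replaced by $i'l\to i'j'\to i'k\rightsquigarrow ik$ without changing the weight. By \eqref{eq:trans}, these two pivots merge into one, or cancel if $l=k$. This contradicts minimality.

An inward pivot $ik\to ij$ begins a segment $ik\to ij\rightsquigarrow i'j'\to i'l$. The argument above gives the same jump and the same identity \eqref{eq:swap}. Taking reciprocals, we replace the segment by $ik\rightsquigarrow i'k\to i'j'\to i'l$ and reach the same contradiction.
\end{proof}

It remains to express the geometry of the tiling in terms of walks.

\begin{lemma}\label{lem:walks}
Let $P$ be a cell and let $L\in O_P$.
\begin{enumerate}
\item If $\varepsilon_I,\varepsilon_J\subseteq P$, then there is a walk from $I$ to $J$ of weight $\phi_I(L)/\phi_J(L)$.
\item Suppose that $P$ shares a non-vertical facet with a cell $P'$ and lies below it. Then there is a pivot $I\to J$ of weight $0$ with $\varepsilon_I\subseteq P$ and $\varepsilon_J\subseteq P'$.
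\end{enumerate}
\end{lemma}

\begin{proof}
(1) This is clear if $I$ and $J$ intersect. Let $I=ij$ and $J=kl$ be disjoint. If $P$ contains the vertical edge of one of the pairs $ik,il,jk,jl$, we use two pivots. Otherwise each of these four pairs is collinear with $a$ or with $b$ in $P$. The points $i,j,k,l$ differ from $a$ and $b$, and neither $ij$ nor $kl$ is collinear with $a$ or $b$. So two of the four pairs with a common element cannot both be collinear with $a$, or both with $b$. It follows that each pair is collinear with exactly one of $a$ and $b$. Hence $a\ne b$ in $P$, and none of $i,j,k,l$ is on the line $ab$. Thus $P=P_I=P_J$, and we use a jump.

(2) The matroid of the common facet is a direct sum of connected matroids of ranks $1$ and $2$, on complementary sets $A$ and $B$. Exactly one of $a,b$ is in $A$. Exchanging $a$ and $b$ reverses the vertical direction and inverts $\rho$, so we may assume $a\in A$ and $b\in B$. Then $x(B)\le2$ on $P$ and $x(A)\le1$ on $P'$. In $P$, the set $B$ occupies at least three distinct points of a line, and no point of $A$ is on this line. In $P'$, the points coinciding with $a$ are those of $A$. Two points of $B$ are collinear with $a$ in $P'$ if and only if they coincide in $P$.

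Since the matroid of $P$ is connected, some $j\in A$ differs from $a$ in $P$. Choose $i,k\in B$ such that, in $P$, the points $b,i,k$ are distinct and $i$ is not on the line $aj$. Then $b,i,k$ are also distinct in $P'$. Suppose they are collinear in $P'$. Since the matroid of $P'$ is connected, some $l\in B$ is off their line. If $l$ coincides with $i$ in $P$, replace $i$ by $l$, and otherwise replace $k$ by $l$. In all cases we now have $bik\in P'$, while in $P$ the point $i$ differs from $b$ and $k$ and is not on $aj$. Therefore
$$aij,\ bij,\ aik\in P,\qquad bik\notin P,\qquad aik,\ bik\in P'.$$
So $\varepsilon_{ij}\subseteq P$, $\varepsilon_{ik}\subseteq P'$, and $\rho(ij,ik)=\phi_{ij}(L)/\phi_{ik}(L)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Consider the equivalence relation on $\cV$ generated by $I\sim J$ when $\varepsilon_I$ and $\varepsilon_J$ lie in a common cell. Call its classes \emph{clusters}. Each cell determines a cluster, namely that of its vertical edges.

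By Lemmas~\ref{lem:cycle} and~\ref{lem:walks}(1), there are numbers $c_I\in\bC^*$ such that $c_I/c_J=\phi_I(L)/\phi_J(L)$ whenever $\varepsilon_I,\varepsilon_J\subseteq P$ and $L\in O_P$. Draw an arrow from the cluster of $P$ to the cluster of $P'$ whenever $P,P'$ are as in Lemma~\ref{lem:walks}(2). A directed cycle or a loop would give a closed walk of weight $0$. So the clusters can be numbered $\cV_1,\ldots,\cV_m$ in such a way that all arrows increase the index. These data define a chain satisfying (S1).

To check (S2), let $aI\in P$ and $bI\notin P$. Take a general point $\xi\in P$ very close to $aI$. The segment from $\xi$ to $\xi+v/2$ stays in the interior of $\Delta$ and passes from cell to cell through non-vertical facets. Its endpoint is very close to the midpoint of $\varepsilon_I$, so the last cell contains $\varepsilon_I$ and is different from $P$. Hence $h(I)>h(P)$. The other case is symmetric.
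\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lines}]
Let $X=\oM(3,n)$ with its reduced structure, fix $a\ne b$, and put
$$\cL=\{(x,\Gamma)\in X\times\LM\mid\Gamma\text{ sweeps }Y_x\}.$$
This set is constructible by Chevalley's theorem, and closed in the classical topology by Remark~\ref{rem:criterion}. So it is a closed subvariety. Let $f\colon\cL\to X$ be the projection.

Partition $X$ into locally closed subvarieties $S$ on which the tiling is constant, and let $x\in S$. By Theorem~\ref{thm:exist}, conditions (S1) and (S2) for $Y_x$ have a solution. Condition (S1) says that each cluster lies in one block, and it prescribes the ratios $c_I/c_J$ within each cluster. Condition (S2) is a system of strict inequalities between the positions of the clusters, which depends only on the tiling. Forget all the markings except one in each cluster. This gives a bijective morphism $f^{-1}(S)\to S\times Z_S$, where $Z_S$ is the closed union of those orbits in the smaller Losev--Manin space whose ordered partitions satisfy the inequalities. The relative interiors of their cones partition a nonempty open convex cone. So (H1) holds by Lemma~\ref{lem:acyclic}.

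By Proposition~\ref{prop:move} and Lemma~\ref{lem:points}, we can define $\ev\colon\cC^*\to X$ by
$$Y_{\ev(x,\Gamma,z)}=Y_x(z).$$
This map is continuous by Lemma~\ref{lem:continuity}, Remark~\ref{rem:maximal}, and compactness of $X$. Its value is the unique $x'$ with $Y_{x'}\supseteq Y^-\cup u(W)$. The subchain in Definition~\ref{def:move} is
$$[\nu_0,\nu]=\{z'\in\Gamma\mid z'_I=\infty\text{ whenever }z_I\ne0\},$$
so the graph of $\ev$ is constructible by Chevalley's theorem. Hence $\ev$ is algebraic. We have obtained an $\LM$-homotopy for $\tau_{ab}$, and the theorem follows from Lemma~\ref{lem:constant} and Proposition~\ref{prop:top}.
\end{proof}

The forgetful map $\oM(3,n)\to\oM(3,n-1)$ restricts a broken orbit to the facet $x_n=0$.

\begin{corollary}\label{cor:forget}
Any two points in a fiber of the forgetful map are joined by a chain of rational curves in this fiber.
\end{corollary}

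\begin{proof}
Take $b=n$. The orbits over the facet $x_n=0$ always belong to $Y^-$, so every $Y(z)$ is in the same fiber as $Y$. Thus $Y$ is joined to $\tau_{3n}\tau_{2n}\tau_{1n}Y$ within the fiber. The map $\theta_{1n}\theta_{2n}\theta_{3n}$ sends $\Delta$ into the facet $x_n=0$. As in Lemma~\ref{lem:constant}, it follows that $\tau_{3n}\tau_{2n}\tau_{1n}Y$ depends only on the restriction of $Y$ to this facet.
\end{proof}

\begin{remark}\label{rem:higher}
We explain the comparison with products of simplices made in the Introduction. For any $r$, intersecting with the chart $U=\{p_{[r]}\ne0\}\cong\bC^{r\times(n-r)}$ of $G(r,n)$ gives a morphism from $\oM(r,n)$ to the toric Hilbert scheme of $\Delta_{r-1}\times\Delta_{n-r-1}$. The monomial ideals of this scheme correspond to triangulations, and it is connected if and only if the triangulations are connected by flips \cite{MT02}.

Every monomial ideal is in the image. Indeed, a maximal simplex $\sigma$ of a triangulation is a spanning tree of the complete bipartite graph, and the coordinate subspace $\bC^\sigma\subseteq U$ has a dense $T$-orbit. By integrality of the bipartite matching polytope, the polytope of this orbit is the intersection of $\Delta$ with the cone over $\sigma$ with apex $[r]$. These polytopes tile $\Delta$. All their faces are polytopes of regular matroids, whose realizations form a single $T$-orbit \cite[\S6.6]{Oxl11}. So the closures of the subspaces $\bC^\sigma$ form a broken orbit.

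Every connected component of a toric Hilbert scheme contains a monomial ideal. Hence connectedness of $\oM(r,n)$ implies connectedness by flips. For $r=3$ we recover \cite{San05b}, and \cite{Liu18} shows that $\oM(5,n)$ is disconnected for large $n$. We do not know whether $\oM(4,n)$ is always connected.
\end{remark}

\begin{thebibliography}{GGMS87}

\bibitem[Ale15]{Ale15} V.~Alexeev, \emph{Moduli of weighted hyperplane arrangements}, Advanced Courses in Mathematics, CRM Barcelona, Birkh\"auser, 2015.

\bibitem[Del74]{Del74} P.~Deligne, \emph{Th\'eorie de Hodge, III}, Publ. Math. IH\'ES 44 (1974), 5--77.

\bibitem[Edm70]{Edm70} J.~Edmonds, \emph{Submodular functions, matroids, and certain polyhedra}, in Combinatorial structures and their applications, Gordon and Breach, 1970, 69--87.

\bibitem[Fuj05]{Fuj05} S.~Fujishige, \emph{Submodular functions and optimization}, 2nd ed., Elsevier, 2005.

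\bibitem[GGMS87]{GGMS87} I.~M.~Gelfand, R.~M.~Goresky, R.~D.~MacPherson, and V.~V.~Serganova, \emph{Combinatorial geometries, convex polyhedra, and Schubert cells}, Adv. Math. 63 (1987), 301--316.

\bibitem[GP91]{GP91} L.~Gerritzen and M.~Piwek, \emph{Degeneration of point configurations in the projective plane}, Indag. Math. (N.S.) 2 (1991), 39--56.

\bibitem[HKT06]{HKT06} P.~Hacking, S.~Keel, and J.~Tevelev, \emph{Compactification of the moduli space of hyperplane arrangements}, J. Algebraic Geom. 15 (2006), 657--680.

\bibitem[HS04]{HS04} M.~Haiman and B.~Sturmfels, \emph{Multigraded Hilbert schemes}, J. Algebraic Geom. 13 (2004), 725--769.

\bibitem[Har66]{Har66} R.~Hartshorne, \emph{Connectedness of the Hilbert scheme}, Publ. Math. IH\'ES 29 (1966), 5--48.

\bibitem[Kap93]{Kap93} M.~Kapranov, \emph{Chow quotients of Grassmannians. I}, in I.~M.~Gelfand Seminar, Adv. Soviet Math. 16, Part 2, Amer. Math. Soc., 1993, 29--110.

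\bibitem[KSZ91]{KSZ91} M.~Kapranov, B.~Sturmfels, and A.~Zelevinsky, \emph{Quotients of toric varieties}, Math. Ann. 290 (1991), 643--655.

\bibitem[KT06]{KT06} S.~Keel and J.~Tevelev, \emph{Geometry of Chow quotients of Grassmannians}, Duke Math. J. 134 (2006), 259--311.

\bibitem[Laf03]{Laf03} L.~Lafforgue, \emph{Chirurgie des grassmanniennes}, CRM Monograph Series 19, Amer. Math. Soc., 2003.

\bibitem[Liu16]{Liu16} G.~Liu, \emph{Flip-connectivity of triangulations of the product of a tetrahedron and simplex}, arXiv:1601.06031.

\bibitem[Liu18]{Liu18} G.~Liu, \emph{A zonotope and a product of two simplices with disconnected flip graphs}, Discrete Comput. Geom. 59 (2018), 810--842.

\bibitem[LM00]{LM00} A.~Losev and Yu.~Manin, \emph{New moduli spaces of pointed curves and pencils of flat connections}, Michigan Math. J. 48 (2000), 443--472.

\bibitem[MT02]{MT02} D.~Maclagan and R.~Thomas, \emph{Combinatorics of the toric Hilbert scheme}, Discrete Comput. Geom. 27 (2002), 249--272.

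\bibitem[Oxl11]{Oxl11} J.~Oxley, \emph{Matroid theory}, 2nd ed., Oxford University Press, 2011.

\bibitem[San05a]{San05a} F.~Santos, \emph{Non-connected toric Hilbert schemes}, Math. Ann. 332 (2005), 645--665.

\bibitem[San05b]{San05b} F.~Santos, \emph{The Cayley trick and triangulations of products of simplices}, Contemp. Math. 374, Amer. Math. Soc., 2005, 151--177.

\bibitem[ST22]{ST22} L.~Schaffler and J.~Tevelev, \emph{Compactifications of moduli of points and lines in the projective plane}, Int. Math. Res. Not. (2022), arXiv:2010.03519.

\bibitem[SZ93]{SZ93} B.~Sturmfels and G.~M.~Ziegler, \emph{Extension spaces of oriented matroids}, Discrete Comput. Geom. 10 (1993), 23--45.

\bibitem[Whi77]{Whi77} N.~White, \emph{The basis monomial ring of a matroid}, Adv. Math. 24 (1977), 292--297.

\end{thebibliography}

\end{document}
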